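\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{known}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
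\DeclareMathOperator{\Rk}{Rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}

\title[Lattice actions preserving a distribution]{Actions of higher rank lattices preserving a bracket-generating distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zimmer proved in 1987 that a simple Lie group preserving an $H$-structure on a compact manifold has real rank at most that of $H$. We prove the same bound for non-isometric actions of higher rank lattices. The structure need be neither rigid nor unimodular, and it may be defined only along a bracket-generating distribution. If the ranks are equal and $H$ contains the homotheties, then the structure is flat and every minimal set is a smooth finite cover of a flag manifold. We deduce a sub-Riemannian form of Zimmer's conjecture, valid in every dimension: an invariant bracket-generating distribution has rank at least the real rank, and this value is attained exactly by the lattices of split groups.
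\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem of the Zimmer program is to decide which geometric structures on compact manifolds can be preserved by a given lattice $\Gamma$ in a simple Lie group $G$ of higher rank. Apart from actions that factor through compact groups, one expects $\Gamma$ to meet the same obstructions as $G$.

When the structure determines a volume, cocycle superrigidity is available. When it is rigid, the group acts properly on a bundle of frames. Many natural structures have neither property. This is the case of contact and Engel structures, of many degenerate CR structures, and of distributions with a singular growth vector. This article deals with all first order algebraic structures carried by a bracket-generating distribution. We bound the real rank of $\Gamma$ and describe the geometry when the bound is reached.

\subsection{Earlier results}

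For connected groups, there is an obstruction which requires neither a volume nor rigidity. We write $\Rk H$ for the dimension of a maximal $\R$-split torus of a real algebraic group $H$.

\begin{theorem*}[\cite{Z87}]
If a non-compact connected simple Lie group $G$ with finite center acts non-trivially on a compact manifold and preserves an $H$-structure, with $H$ real algebraic, then $\Rk G\leq \Rk H$.
\end{theorem*}

The case of equality was studied for conformal structures in \cite{BN} and for parabolic geometries in \cite{BFM}. It is natural to ask whether the inequality, and the rigidity of its equality case, persist for lattices.

Pecastaing answered this for uniform lattices and two rigid structures, conformal \cite{P1} and projective \cite{P2}. In maximal rank he obtained flatness and then a global classification. For $H=\GL_d(\R)$, that is, with no structure, the inequality follows from the work of Brown, Fisher and Hurtado on Zimmer's conjecture \cite{BFH1,BFH2}; see also \cite{BDZ,ABZ}. The equality case is then covered by the classification of Brown, Rodriguez Hertz and Wang \cite{BRHW}. The volume-preserving conjecture was recently proved for smooth actions by Lee and Miller \cite{LM}. These forms of Zimmer's conjecture concern manifolds of small dimension. To our knowledge, general structures have not been treated, and no bound was known in terms of the rank of an invariant distribution.

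\subsection{Structures on distributions}

\subsubsection{Definitions}
Let $D\subset TM$ be a smooth distribution of rank $k$ on a closed manifold of dimension $d$. Let $D^j_z$ be the span of the values at $z$ of the brackets of length at most $j$ of local sections of $D$, and put $D^0=0$. The distribution is \emph{bracket-generating} if $D^s=TM$ for some $s$. It is \emph{equiregular} if moreover each $\dim D^j_z$ is independent of $z$.

Let $H<\GL_k(\R)$ be Zariski closed. An \emph{$H$-structure on $D$} is a smooth reduction $\cH$ of the frame bundle of $D$ to $H$. For $D=TM$ this is the usual notion. For $H=\GL_k(\R)$ it is just the distribution.

Give positive integer weights $w_1,\dots,w_d$ to the coordinates $y_1,\dots,y_d$ of $\R^d$, with $w_i=1$ exactly when $i\leq k$. A \emph{homogeneous frame} is a family of polynomial vector fields $Y_1,\dots,Y_k$ such that $Y_iy_j=\delta_{ij}$ for $j\leq k$, and $Y_iy_j$ is homogeneous of weight $w_j-1$ for all $j$. Such fields generate a graded nilpotent Lie algebra. They describe the tangent cones of sub-Riemannian geometry \cite{Bel}.

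\begin{definition}
The structure $(D,\cH)$ is \emph{flat} if every point of $M$ lies in a chart in which some section of $\cH$ is the restriction of a homogeneous frame.
\end{definition}

For $D=TM$, this says that the $H$-structure is integrable. For equiregular $D$, the charts we construct identify $(D,\cH)$ locally with a left-invariant structure on the first layer of a Carnot group (Lemma \ref{lem:carnot}).

\subsubsection{Standard examples}

\begin{example}\label{ex:flag}
Let $P<G$ be a minimal parabolic subgroup. The negative simple root spaces define a $G$-invariant bracket-generating distribution on $G/P$. Its rank is the sum of the multiplicities of the simple roots, which is $\Rk G$ when $G$ is split. Thus lattices in the split group $E_8$ preserve a distribution of rank $8$, although they have no infinite smooth action in dimension less than $57$.
\end{example}

\begin{example}\label{ex:prolong}
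The Cartan prolongation of $(M,D)$ is the bundle $\mathbf P(D)$ of lines in $D$, with the distribution whose value at a line is the preimage of that line. It is bracket-generating of rank $k$, the dimension increases by $k-1$, and automorphisms of $D$ lift. Iterating from Example \ref{ex:flag} gives actions with the same $k$ in arbitrarily large dimension. In general these distributions are not equiregular.
\end{example}

\subsection{Main result: rank bound and flatness}

We call an action \emph{isometric} if it preserves a smooth Riemannian metric. We write $\fa\subset\fg$ for a Cartan subspace and $\fm\oplus\fa$ for its centralizer, with $\fm$ compact.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a lattice in a connected simple Lie group $G$ with finite center and $\Rk G\geq2$. Let $\alpha:\Gamma\to\Diff^\infty(M)$ be a non-isometric action on a closed connected manifold. Suppose that $\alpha$ preserves a bracket-generating distribution $D$ and an $H$-structure $\cH$ on $D$. Then
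\[
\Rk G\leq\Rk H .
\]
If $\Rk G=\Rk H$ and $H$ contains the homotheties, then:
\begin{enumerate}
\item $(D,\cH)$ is flat;
\item $\Gamma$ has finitely many minimal sets, and each is a smooth submanifold which is an equivariant finite cover of $G/Q$ for some proper parabolic subgroup $Q$;
\item $\fm\oplus\fa$ embeds into $\fh$, with $\fa$ sent onto the Lie algebra of a maximal $\R$-split torus.
\end{enumerate}
\end{theorem}

For $D=TM$ and $H$ a group of similarities, the bound and (1) give the main theorem of \cite{P1}, with no cocompactness assumption. For a CR manifold of finite type, of CR dimension $m$ and any codimension, we take $H=\GL_m(\C)$. Then $\Rk G\leq m$, and by (3) equality forces $G$ to be quasi-split.

\begin{remark}
The hypothesis on homotheties cannot be dropped. The action of $\Gamma$ on a compact quotient $G/\Lambda$ preserves a structure whose group is the Zariski closure of $\Ad(G)$. The ranks are equal, but the Killing metric is not flat.
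\end{remark}

\subsection{The optimal rank of an invariant distribution}

\begin{definition}
Let $k(\Gamma)$ be the least rank of a bracket-generating distribution preserved by a non-isometric smooth action of $\Gamma$ on a closed connected manifold, of any dimension.
\end{definition}

\begin{theorem}\label{thm:rank}
For $\Gamma<G$ as above, $k(\Gamma)\geq\Rk G$, with equality if and only if $G$ is $\R$-split. An equiregular distribution of rank $\Rk G$ preserved by a non-isometric action of $\Gamma$ is locally isomorphic to the horizontal distribution of a Carnot group.
\end{theorem}

In particular, $\Gamma$ has a non-isometric action preserving a bracket-generating plane field if and only if $G$ is locally isomorphic to $\SL_3(\R)$, $\Sp_4(\R)$ or the split group $G_2$. With Example \ref{ex:flag}, we also get $k(\Gamma)=r+1$ for lattices in $\SO_0(r,r+2)$. We do not determine $k(\Gamma)$ for the other non-split groups. Nor do we classify the actions of maximal rank globally; by Example \ref{ex:prolong}, $M$ need not cover a flag manifold.

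\subsection{Plan of the article and ideas of the proofs}

Section \ref{s:suspension} states the results that we quote. In Section \ref{s:bound} we observe that the Lyapunov functionals along $D$ determine all the others, and that they span a space of dimension at most $\Rk H$. The inequality is then a short deduction from \cite{BFH2,BDZ}. The rest of the article concerns the case of equality.

In that case, some direction of $\fa$ has all its exponents along $D$ equal to $-1$. The use of such a direction to prove flatness near every compact invariant set is due to Pecastaing \cite{P1} for conformal structures, where it relies on the Cartan connection and its curvature. Neither exists here. In Section \ref{s:poly} we attach to each stable manifold an algebra of polynomials, defined by a growth condition along the orbit. It provides the flat charts in Section \ref{s:flat}.

The same algebra allows us, in Section \ref{s:minimal}, to apply the finite-dimensionality argument from Margulis' proof of superrigidity \cite{Mar} to a measurable boundary map. This produces the flag manifolds. Smoothness of boundary maps was obtained in other settings, by means of normal forms, in \cite{KaSp,GS,BRHW}. In Section \ref{s:centralizer} we compare the tangent space of a minimal set with the brackets of $D$, and obtain (3) and Theorem \ref{thm:rank}.

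\subsection{Conventions}

From now on $G,\Gamma,\alpha,D,\cH$ are as in Theorem \ref{thm:main}. We put $r=\Rk G$ and fix $s$ with $D^s=TM$. Let $A$, $K_0$ and $Z=K_0A$ be the connected subgroups with Lie algebras $\fa$, $\fm$ and $\fm\oplus\fa$. The restricted root spaces are denoted by $\fg_\beta$, and $|\gamma|$ is a word length on $\Gamma$. We fix a Riemannian metric on $M$ and measure derivatives in its normal coordinates. We use freely Moore's ergodicity theorem, the local closedness of orbits of real algebraic actions, and the cocycle reduction lemma; see \cite{Zbook}.

\section{The suspension and its vertical cocycle}\label{s:suspension}

\subsection{Return maps}

The suspension $M^\alpha$ is the quotient of $G\times M$ by $(g,z)\sim(g\gamma^{-1},\gamma z)$. It fibers over $G/\Gamma$, and $G$ acts on it by $h[g,z]=[hg,z]$. The bundles $TM$, $D$, $\cH$ and the jet bundles of $M$ induce $G$-bundles over $M^\alpha$, which we call \emph{vertical} and denote by the same letters.

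Given a Borel fundamental domain $\cF\subset G$, define $\kappa(g)\in\Gamma$ by $g\kappa(g)^{-1}\in\cF$. Equip $G$ with a right-invariant Riemannian metric, and let $\Delta$ be the distance to the base point in $G/\Gamma$. The function $\Delta$ is integrable, and $\cF$ can be chosen so that
\begin{equation}\label{eq:return}
|\kappa(hg)|\leq C\big(1+\dist(e,h)+\Delta(g\Gamma)\big)\qquad(g\in\cF,\ h\in G).
\end{equation}
This is clear for uniform lattices. In general it rests on \cite{LMR}; see \cite[Section 4]{BDZ}.

Vertical objects are measured through the identification $M^\alpha\simeq\cF\times M$. The $C^\ell$ norm of $\alpha(\gamma)$ is at most exponential in $|\gamma|$. Hence all vertical jet cocycles are log-integrable for any measure that projects to the Haar measure.

\begin{definition}
A probability measure on $M^\alpha$ is \emph{admissible} if it is $A$-invariant, $A$-ergodic, and projects to the Haar measure of $G/\Gamma$.
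\end{definition}

If $F\subset M$ is non-empty, closed and invariant, then $(G\times F)/\Gamma$ carries an admissible measure. Indeed, the probability measures on it that project to the Haar measure form a compact convex set, in which $A$ has a fixed point. Almost all ergodic components of this fixed point are admissible, by Moore's theorem.

For an admissible measure, Oseledets' theorem splits each vertical linear cocycle according to finitely many \emph{Lyapunov functionals} in $\fa^*$. We call those of $TM$ \emph{vertical functionals}, and those of $D$ \emph{functionals along $D$}.

\subsection{Results from the Zimmer program}

\begin{known}[Brown--Fisher--Hurtado]\label{k:BFH}
A non-isometric smooth action of $\Gamma$ on a closed manifold has an admissible measure with a non-zero vertical functional.
\end{known}

Indeed, if there is no such measure, derivatives grow subexponentially by \cite[Theorem D]{BFH2}. By \cite[Theorem 2.4]{BFH1} and \cite{dlS}, there is then an invariant $C^\ell$ metric for every $\ell$. The closure of $\alpha(\Gamma)$ is thus a compact Lie group of smooth diffeomorphisms, and averaging gives a smooth invariant metric.

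\begin{known}[{\cite[Proposition 4]{BDZ}}]\label{k:inv}
Let $\mu$ be admissible, and let $X\in\fa$ satisfy $\chi(X)\leq0$ for every vertical functional $\chi$. Then $\mu$ is invariant under $\exp\fg_\beta$ for every root $\beta$ with $\beta(X)>0$.
\end{known}

The cited proposition is stated for $\exp X$-ergodic measures projecting to the Haar measure, and we apply it to the ergodic components of $\mu$. For $X\neq0$, the root groups with $\beta(X)\neq0$ generate $G$. So \emph{if all vertical functionals vanish at some $X\neq0$, then $\mu$ is $G$-invariant}. This use of their common kernel is due to Hurtado; see \cite{BDZ}.

\begin{known}[Zimmer; Lee--Miller]\label{k:LM}
Consider a smooth action of $\Gamma$ on a closed connected manifold of dimension at least $2$. If it has a $G$-invariant admissible measure whose vertical functionals are all zero, then it is isometric.
\end{known}

This combines two results. By cocycle superrigidity \cite[Theorem 1.4]{FM}, the vertical derivative is cohomologous to the product of a representation and a commuting compact-valued cocycle. The functionals are the weights of the representation, which is therefore trivial. Thus $\Gamma$ preserves a probability measure on $M$ and a measurable Riemannian metric defined almost everywhere for it. By \cite[Theorem 1.4]{LM}, a smooth action of a Kazhdan group with these two properties, on a closed connected manifold of dimension at least $2$, is isometric.

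We use Theorem \ref{k:LM} only to reach every point in (1) and every minimal set in (2). The inequality and (3) do not depend on it.

\subsection{Equivariant linear maps}

\begin{lemma}\label{lem:equiv}
A measurable equivariant linear map between two log-integrable invertible cocycles, over an invertible probability-preserving transformation, sends the Oseledets space of exponent $\lambda$ into the Oseledets space of exponent $\lambda$.
\end{lemma}

\begin{proof}
Almost every orbit returns infinitely often, in both time directions, to a set on which the map is bounded. So the image of a vector of exponent $\lambda$ has forward growth rate at most $\lambda$ and backward growth rate at most $-\lambda$. All its other Oseledets components vanish.
\end{proof}

The same holds for Lyapunov functionals, by choosing an element of $\fa$ at which they take distinct values.

\section{Lyapunov functionals along the distribution}\label{s:bound}

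\subsection{Relations coming from brackets}

For sections $Y_1,\dots,Y_j$ of $D$, the class of $[Y_1,[Y_2,\dots,Y_j]](z)$ modulo $D_z^{j-1}$ is multiplied by $f(z)$ when one of the $Y_i$ is multiplied by a function $f$. It therefore defines a surjective linear map
\begin{equation}\label{eq:bracket}
b^j_z:D_z^{\otimes j}\longrightarrow D^j_z/D^{j-1}_z ,
\end{equation}
which is natural under automorphisms of $D$. No equiregularity is needed. The first assertion below is a relation of the kind found in \cite{CNS}.

\begin{lemma}\label{lem:span}
Let $\mu$ be admissible. Every functional of $D^j/D^{j-1}$ is a sum of $j$ functionals along $D$. If some vertical functional is non-zero, then the functionals along $D$ span $\fa^*$.
\end{lemma}

\begin{proof}
The $D^j$ are invariant measurable subbundles, of almost everywhere constant rank. The first assertion follows from \eqref{eq:bracket} and Lemma \ref{lem:equiv}.

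Suppose that the functionals along $D$ vanish at some $X\neq0$. Then all vertical functionals vanish at $X$, and $\mu$ is $G$-invariant. The Weyl group therefore permutes the vertical functionals. It acts irreducibly on $\fa^*$, so their span, which is a proper subspace, is zero.
\end{proof}

\subsection{Relations coming from the structure group}

\begin{definition}
An admissible measure is \emph{contracting} if there is $X_0\in\fa$ at which all functionals along $D$ equal $-1$.
\end{definition}

By Lemma \ref{lem:span}, $\exp X_0$ then has the single exponent $-j$ on $D^j/D^{j-1}$. \emph{A contracting measure is never $G$-invariant.} Indeed, for a $G$-invariant measure, the integral of the logarithm of the vertical Jacobian is a measurable homomorphism $G\to\R$, hence zero.

\begin{proposition}\label{prop:bound}
Let $\mu$ be admissible, with a non-zero vertical functional. Then $r\leq\Rk H$. If $r=\Rk H$ and $H$ contains the homotheties, then $\mu$ is contracting.
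\end{proposition}

\begin{proof}
Let $D=D_1\oplus\dots\oplus D_p$ be the Oseledets splitting, with functionals $\chi_1,\dots,\chi_p$. Read in frames of $\cH$, it defines an $A$-invariant map to the space of $H$-orbits of splittings of $\R^k$. These orbits are locally closed, so the map is essentially constant. Hence there are a splitting $\R^k=V_1\oplus\dots\oplus V_p$ and a measurable section of $\cH$ sending $V_i$ to $D_i$. In this section, the cocycle $h(a,x)$ takes values in the algebraic subgroup $H_1<H$ that preserves every $V_i$.

Consider the homomorphism
\[
\theta:H_1\to\R^p,\qquad
\theta(h)=\Big(\frac{\log|\det(h|_{V_i})|}{\dim V_i}\Big)_{1\leq i\leq p}.
\]
It vanishes on unipotent, semisimple and compact subgroups, and $H_1$ has finitely many components. By the Levi decomposition, $\theta(H_1)$ is the image of a split torus. It is thus a vector subspace of dimension at most $\Rk H$.

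For $X\in\fa$, the vectors $\frac1n\theta(h(\exp nX,x))$ converge in measure to $(\chi_i(X))_i$. This is because changing the measurable frames of the $D_i$ only adds a coboundary. So $X\mapsto(\chi_i(X))_i$ maps $\fa$ into $\theta(H_1)$. By Lemma \ref{lem:span} this map is injective, and $r\leq\Rk H$.

If equality holds, the map is onto $\theta(H_1)$. If moreover $H$ contains the homotheties, so does $H_1$, and $(-1,\dots,-1)\in\theta(H_1)$.
\end{proof}

Together with Theorem \ref{k:BFH}, this proves the inequality of Theorem \ref{thm:main}. \emph{Until the proof of that theorem is complete, we assume that $r=\Rk H$ and that $H$ contains the homotheties.} Note that $d\geq k\geq r\geq2$.

\begin{proposition}\label{prop:all}
Every admissible measure is contracting.
\end{proposition}

\begin{proof}
Otherwise, by Proposition \ref{prop:bound}, its vertical functionals are all zero. It is then $G$-invariant, and Theorem \ref{k:LM} shows that $\alpha$ is isometric, a contradiction.
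\end{proof}

\section{Polynomials on stable manifolds}\label{s:poly}

Fix a contracting measure $\mu$ and put $a=\exp X_0$. The results of this section are a variant of non-stationary normal forms \cite{GK,KS,Mel}. We give the proofs because we need an intrinsic description of the polynomials.

\subsection{Definition and invariance}

Call $g\in G$ \emph{slow} if $\Delta(a^ng\Gamma)=o(n)$ as $n\to+\infty$. Almost every $g$ is slow, since $\Delta$ is integrable. For slow $g$ and $z\in M$, put
\[
\gamma_n=\kappa(a^ng),\qquad z_n=\gamma_nz,\qquad \varphi_n=\gamma_{n+1}\gamma_n^{-1}.
\]
By \eqref{eq:return}, $|\varphi_n|=o(n)$, so every $C^\ell$ norm of $\varphi_n^{\pm1}$ is at most $e^{o(n)}$.

Two points $z',z''\in M$ are \emph{$g$-equivalent} if
\[
\limsup_{n\to+\infty}\tfrac1n\log\dist(\gamma_nz',\gamma_nz'')\leq-1 .
\]
Let $W(g,z)$ be the class of $z$. When this class is open and $w\geq0$ is an integer, let $\cP^w(g,z)$ be the space of smooth functions $f$ on $W(g,z)$ with the following property: for every compact $C\subset W(g,z)$ and every $\ell$,
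\begin{equation}\label{eq:growth}
\sup_{\gamma_nC}\|j^\ell(f\circ\gamma_n^{-1})\|\leq e^{wn+o(n)} .
\end{equation}
Clearly $\cP^w\cP^{w'}\subset\cP^{w+w'}$. Replacing $(g,z)$ by $(g\gamma^{-1},\gamma z)$ transports these objects by $\gamma$. So they can be regarded as objects $W(x)$, $\cP^w(x)$ in the fiber through $x=[g,z]$.

\begin{lemma}\label{lem:invariance}
Let $g$ be slow, and let $h\in G$ be such that $(a^nha^{-n})_{n\geq0}$ is bounded. Then $hg$ is slow, and $g$ and $hg$ define the same equivalence relation on $M$ and the same spaces $\cP^w$ on its open classes.
\end{lemma}

\begin{proof}
The first assertion is clear. By \eqref{eq:return}, $\kappa(a^nhg)\gamma_n^{-1}$ has length $o(n)$. Composition with such elements changes no exponential rate.
\end{proof}

\begin{lemma}\label{lem:pesin}
For $\mu$-almost every $x=[g,z]$, the set $W=W(g,z)$ is open and connected. For every compact $C\subset W$, every $\ell$ and every $\eps>0$, there is $K$ such that for all $m\geq n\geq0$:
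\begin{enumerate}
\item $\gamma_mC$ lies within distance $Ke^{-m+\eps m}$ of $z_m$;
\item on $\gamma_nC$, the derivatives of orders $1,\dots,\ell$ of $\gamma_m\gamma_n^{-1}$ are bounded by $Ke^{-(m-n)+\eps m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual argument with Lyapunov charts. Let $\eps<1/4$; the constant $K$ may change from line to line. The top vertical exponent is $-1$, so Oseledets regularity gives $\|d_{z_n}(\gamma_m\gamma_n^{-1})\|\leq Ke^{-(m-n)+\eps m}$. The norms
\[
\|v\|_n=\sup_{m\geq n}e^{(1-\eps)(m-n)}\|d_{z_n}(\gamma_m\gamma_n^{-1})v\|
\]
on $T_{z_n}M$ satisfy $\|v\|\leq\|v\|_n\leq Ke^{\eps n}\|v\|$. For these norms, $d_{z_n}\varphi_n$ has norm at most $e^{-1+\eps}$, and the derivatives of $\varphi_n$ of any fixed order are bounded by $Ke^{2\eps n}$.

Hence, for small $\delta$, the map $\varphi_n$ is $e^{-1+2\eps}$-Lipschitz on the ball $B_n$ of radius $\delta e^{-2\eps n}$ around $z_n$, and sends it into $B_{n+1}$. The increasing union $\bigcup_n\gamma_n^{-1}B_n$ contains every point whose orbit approaches $(z_n)$ at a rate less than $-2\eps$. All of its points have rate at most $-1+2\eps$. So this union does not depend on $\eps<1/4$, and it equals $W$. This shows that $W$ is open and connected. It also gives (1) and the case $\ell=1$ of (2), with $\eps$ replaced by a multiple.

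Take $n$ large enough that $\gamma_nC\subset B_n$; smaller $n$ only affect $K$. Let $u_j(m)$ be the supremum on $\gamma_nC$ of the $j$-th derivative of $\gamma_m\gamma_n^{-1}$, measured with $\|\cdot\|_m$ in the target. The chain rule gives
\[
u_j(m+1)\leq e^{-1+2\eps}u_j(m)+Ke^{2\eps m}\,\Pi_j(m),
\]
where $\Pi_j(m)$ is a finite sum of products of at least two terms $u_i(m)$ with $i<j$. By induction on $j$, we get $u_j(m)\leq Ke^{-(m-n)+c_j\eps m}$ with $c_j$ independent of $\eps$. As $\eps$ is arbitrary, (2) follows.
\end{proof}

In particular, the image under $\gamma_n$ of a smooth path in $W$ has length at most $e^{-n+o(n)}$.

\begin{lemma}\label{lem:unique}
An element of $\cP^w(g,z)$ whose $w$-jet vanishes at $z$ is zero.
\end{lemma}

\begin{proof}
Join $z$ to $z'\in W$ by a smooth path $c$. The function $f\circ\gamma_n^{-1}$ has zero $w$-jet at $z_n$. Its derivatives of order $w+1$ along $\gamma_nc$ are at most $e^{wn+o(n)}$. Integrating $w+1$ times along $\gamma_nc$ gives $|f(z')|\leq e^{wn-(w+1)n+o(n)}$, so $f(z')=0$.
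\end{proof}

\subsection{Homogeneous coordinates}

Let $J^\ell_x$ be the space of $\ell$-jets at $z$ of functions vanishing at $z$. The element $a$ acts on these spaces by push-forward. The exponents of this cocycle are positive integers, and those on the kernel of $J^{\ell+1}\to J^\ell$ are at least $\ell+1$. Write $J^{\ell,w}$ for the Oseledets space of exponent $w$.

By Lemma \ref{lem:equiv}, truncation maps $J^{\ell+1,w}$ onto $J^{\ell,w}$, bijectively when $\ell\geq w$. The inverse limit is a finite-dimensional space $R^w_x$ of formal power series at $z$. Put $R^0_x=\R$. Multiplication of jets is equivariant, so the same lemma gives $R^wR^{w'}\subset R^{w+w'}$.

\begin{lemma}\label{lem:exist}
Every $\hat f\in R^w_x$ is the Taylor series of a unique $f\in\cP^w(x)$.
\end{lemma}

\begin{proof}
Fix $L\geq w$. Let $p_n$ be the Taylor polynomial of order $L$ of $\hat f\circ\gamma_n^{-1}$ at $z_n$, multiplied by a cutoff function of fixed radius. All its $C^\ell$ norms are at most $e^{wn+o(n)}$. The same holds for
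\[
q_n=p_{n+1}\circ\varphi_n-p_n,
\]
whose $L$-jet at $z_n$ is zero.

Let $C\subset W$ be compact. By Lemma \ref{lem:pesin}(1), the $j$-th derivative of $q_m$ on $\gamma_mC$ is at most $\exp(wm-\max(L+1-j,0)\,m+o(m))$. In a derivative of $q_m\circ\gamma_m\gamma_n^{-1}$, this term is multiplied by $j$ derivatives of $\gamma_m\gamma_n^{-1}$. Lemma \ref{lem:pesin}(2) therefore gives, for all $\ell$ and $\eps>0$,
\[
\sup_{\gamma_nC}\|j^\ell(q_m\circ\gamma_m\gamma_n^{-1})\|\leq Ke^{wm-(L+1)(m-n)+\eps m}.
\]
For $\eps<1$, the sum over $m\geq n$ is at most $K'e^{(w+\eps)n}$. Hence $p_n\circ\gamma_n$ converges in $C^\infty(W)$ to a function $f$, and
\[
f\circ\gamma_n^{-1}=p_n+\sum_{m\geq n}q_m\circ\gamma_m\gamma_n^{-1}
\]
satisfies \eqref{eq:growth}. The $L$-jet of $f$ at $z$ is that of $\hat f$. By Lemma \ref{lem:unique}, $f$ is unique and independent of $L$.
\end{proof}

From now on we regard $R^w_x$ as a space of functions on $W(x)$. The construction is measurable in $x$. Choose $y_i\in R^{w_i}_x$, $1\leq i\leq d$, whose differentials form a basis of $T^*_zM$. The weights satisfy $1\leq w_i\leq s$. The space $D_z$ is the Oseledets space of exponent $-1$ in $T_zM$. So exactly $k$ of the $y_i$ have weight $1$, say the first $k$, and their differentials restrict to a basis of $D_z^*$.

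\begin{proposition}\label{prop:coord}
For almost every $x$:
\begin{enumerate}
\item $R^w_x$ is the space of homogeneous polynomials of weight $w$ in $y_1,\dots,y_d$, and $\cP^w(x)=\bigoplus_{w'\leq w}R^{w'}_x$;
\item $y=(y_1,\dots,y_d):W(x)\to\R^d$ is an open embedding, and $dy_1,\dots,dy_k$ restrict to a coframe of $D$ on $W(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The monomials in the $y_i$ of ordinary degree $1,\dots,\ell$ form a basis of $J^\ell_x$. Each lies in the Oseledets space given by its weight, which proves the first assertion. If $f\in\cP^w$, the $w$-jet of $f-f(z)$ has forward exponent at most $w$. So the $w$-jet of $f$ is that of a polynomial of weight at most $w$, and Lemma \ref{lem:unique} shows that $f$ is this polynomial.

(2) By (1), it suffices to show that $\cP^s(x)$ separates points and tangent vectors of $W(x)$, and that $\cP^1(x)$ separates the vectors of $D$ at each point. These properties hold on a vertical ball around $x$, of measurable radius $\varrho(x)>0$. The spaces $\cP^w$ are $a$-equivariant by Lemma \ref{lem:invariance}. By recurrence, $\varrho(a^nx)$ does not tend to $0$. Hence every compact subset of $W(x)$ is sent by some $a^n$ into the ball of radius $\varrho(a^nx)$ around $a^nx$, and the properties hold on it.
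\end{proof}

\section{Flatness in maximal rank}\label{s:flat}

\subsection{A flat chart}

Keep $x=[g,z]$ typical. Let $Y=(Y_1,\dots,Y_k)$ be the frame of $D$ on $W=W(g,z)$ that is dual to $dy_1,\dots,dy_k$.

\begin{proposition}\label{prop:flat}
In the chart $y$, the frame $Y$ is homogeneous. After a linear change of $y_1,\dots,y_k$, it is a section of $\cH$.
\end{proposition}

\begin{proof}
Cover $M$ by finitely many open sets carrying frames of $D$ that extend to neighborhoods of their closures. Let $C\subset W$ be compact. For large $n$, the set $\gamma_nC$ lies in the domain of one of these frames, say $\eta$. Put
\[
T_n=e^{-n}\big(\eta_j(y_i\circ\gamma_n^{-1})\big)_{1\leq i,j\leq k},
\qquad\text{so that}\qquad
(\gamma_n)_*Y=e^{-n}\,\eta\,T_n^{-1}.
\]
On $\gamma_nC$, all jets of $T_n$ are at most $e^{o(n)}$, because $y_1,\dots,y_k\in\cP^1$. Also $\|T_n^{-1}\|\leq e^{o(n)}$ there, by Lemma \ref{lem:pesin}(2). Hence all jets of $T_n^{-1}$ are at most $e^{o(n)}$, and those of $(\gamma_n)_*Y_i$ are at most $e^{-n+o(n)}$. It follows that $Y_i\cP^w\subset\cP^{w-1}$ for $w\geq1$.

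For $\lambda\in(R^1_x)^*$, let $Y_\lambda$ be the section of $D$ such that $Y_\lambda f=\lambda(f)$ for all $f\in R^1_x$. It is a linear combination of the $Y_i$ with constant coefficients. The map
\[
(R^1_x)^*\otimes R^w_x\longrightarrow\cP^{w-1}(x)=\bigoplus_{w'<w}R^{w'}_x,\qquad\lambda\otimes f\longmapsto Y_\lambda f,
\]
is measurable and $a$-equivariant, and its source has the single exponent $w-1$. By Lemma \ref{lem:equiv} its image lies in $R^{w-1}_x$. So $Y_iy_j$ is homogeneous of weight $w_j-1$.

We turn to $\cH$. By Chevalley's theorem, $H$ is the stabilizer of a line $l$ in a rational representation $(\tau,V)$ of $\GL_k(\R)$. For a frame $\xi$ of $D$, choose $b\in\GL_k(\R)$ with $\xi b\in\cH$ and put $\sigma(\xi)=\tau(b)l\in\mathbf P(V)$. The map $\sigma$ is smooth and $\Gamma$-invariant, and $\sigma(\xi b)=\tau(b)^{-1}\sigma(\xi)$ for all $b$. It is invariant under homotheties, since these are central and lie in $H$. Therefore
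\[
\sigma(Y)=\big(\tau(T_n)\,\sigma(\eta)\big)\circ\gamma_n\quad\text{near }C.
\]
The derivative of $\tau(T_n)\sigma(\eta)$ on $\gamma_nC$ is at most $e^{o(n)}$, and that of $\gamma_n$ on $C$ is at most $e^{-n+o(n)}$. So $\sigma(Y)$ has zero derivative and is constant on $W$. This means that $Yb$ is a section of $\cH$ for some constant matrix $b$.
\end{proof}

\begin{lemma}\label{lem:carnot}
If $D$ is equiregular, then $(W,Y)$ is locally isomorphic to a Carnot group with a left-invariant frame of its first layer.
\end{lemma}

\begin{proof}
This is standard; compare \cite{Bel}. Let $\fn=\bigoplus_j\fn_j$ be the graded Lie algebra generated by the $Y_i$, where $\fn_j$ lowers weights by $j$. The values of $\fn_j$ at $0=y(z)$ lie in the span of the $\partial_i$ with $w_i=j$. As $D$ is bracket-generating, there are $N_i\in\fn_{w_i}$ with $N_i(0)=\partial_i$. By homogeneity, $N_i-\partial_i$ only involves the $\partial_l$ with $w_l>w_i$. So the $N_i$ form a frame everywhere. By equiregularity, those with $w_i\leq j$ form a frame of $D^j$ on $W$.

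An element of $\fn_j$ vanishing at $0$ only involves the $\partial_l$ with $w_l>j$. It is also a section of $D^j$, so it is zero. Hence the frame $(N_i)$ is a basis of $\fn$, and it identifies $W$ locally with the corresponding group.
\end{proof}

\subsection{Conclusion}

The set of points that lie in a flat chart is open and $\Gamma$-invariant. Suppose that its complement $F$ is non-empty. Then $(G\times F)/\Gamma$ carries an admissible measure, which is contracting by Proposition \ref{prop:all}. Proposition \ref{prop:flat} gives a flat chart around a point of $F$, a contradiction. This proves Theorem \ref{thm:main}(1). If $D$ is equiregular, the same argument with Lemma \ref{lem:carnot} gives a Carnot group chart around every point.

\section{Minimal sets and flag manifolds}\label{s:minimal}

We keep a contracting measure $\mu$ and $a=\exp X_0$. Let $Q_0$ and $U^-$ be the connected subgroups with Lie algebras
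\[
\fq_0=\fm\oplus\fa\oplus\bigoplus_{\beta(X_0)\geq0}\fg_\beta,
\qquad
\fu^-=\bigoplus_{\beta(X_0)<0}\fg_\beta .
\]
Lemma \ref{lem:invariance} applies to all elements of $Z$ and of $U^-$.

We write flag manifolds as $Q\backslash G$, with $\gamma$ acting by right multiplication by $\gamma^{-1}$. The action of a lattice on a flag manifold is minimal and proximal \cite{Mos,Fur}. We will use the following consequence.

\begin{lemma}\label{lem:cover}
In a $\Gamma$-equivariant finite cover of a flag manifold, every closed invariant subset is open.
\end{lemma}

\begin{proof}
The number of its points in a fiber is upper semicontinuous and invariant, hence constant by minimality. Being closed, the subset is then locally a union of sheets.
\end{proof}

\subsection{A finite-valued boundary map}

\begin{lemma}\label{lem:atoms}
The measure $\mu$ is $Q_0$-invariant, and every $b\in A\setminus\{e\}$ is ergodic for it. Its conditional measures on the fibers are uniform on sets of a fixed finite cardinality $N$.
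\end{lemma}

\begin{proof}
Put $\bar\mu=\int_{K_0}c_*\mu\,dc$. This measure is $Z$-invariant and $Z$-ergodic, and each $c_*\mu$ is contracting with the same $X_0$. We first show that the conditional measures of $\bar\mu$ have atoms, by the classical argument for negative exponents \cite{RW}.

By Lemma \ref{lem:pesin}, almost every point is the center of a vertical ball of positive conditional mass whose images under $a^n$ shrink to points. So there are $\delta>0$, a set $S$ with $\bar\mu(S)\geq\delta$, and radii $\eps_n\downarrow0$ with the following property: the vertical $\eps_n$-ball around almost every point of $a^nS$ has conditional mass at least $\delta$. Letting $n\to\infty$, we see that the atoms of mass at least $\delta$ form a set of positive measure. The mass of the atom at a point is $Z$-invariant, so it is almost everywhere equal to a constant $1/N$.

Let $b\in A\setminus\{e\}$. Since $b$ is ergodic on $G/\Gamma$, the measure of a $b$-invariant set is a multiple of $1/N$. Hence $\bar\mu$ has finitely many $b$-ergodic components. The connected group $Z$ permutes them continuously, so it fixes each of them. Thus $b$ is ergodic for $\bar\mu$. In particular $\bar\mu$ is $A$-ergodic, which forces $\bar\mu=\mu$.

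Finally, if $\beta(X_0)\geq0$, there is $X$ near $X_0$ at which $\beta$ is positive and all vertical functionals are negative. Theorem \ref{k:inv} gives invariance under $\exp\fg_\beta$.
\end{proof}

Let $\Phi(g)\subset M$ be the set of $z$ such that $[g,z]$ is an atom. After a modification on a null set, $\Phi$ is defined on a conull $\Gamma$-invariant subset of $Q_0\backslash G$, and
\begin{equation}\label{eq:Phi}
\Phi(qg\gamma^{-1})=\gamma\,\Phi(g)\qquad(q\in Q_0,\ \gamma\in\Gamma).
\end{equation}

\begin{lemma}\label{lem:branch}
Let $u\in U^-$. For almost every $g$, the relation of $g$-equivalence defines a bijection from $\Phi(g)$ to $\Phi(ug)$.
\end{lemma}

\begin{proof}
We may take $g\in\cF$. Put $g_n=a^ng\gamma_n^{-1}\in\cF$. The map $g\mapsto g_n$ preserves the measure of $\cF$, and $\Phi(g_n)=\gamma_n\Phi(g)$. By recurrence, the least distance between distinct points of $\Phi(g_n)$ does not tend to $0$. So distinct points of $\Phi(g)$ are not $g$-equivalent. By Lemma \ref{lem:invariance}, neither are distinct points of $\Phi(ug)$.

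Put $u_n=a^nua^{-n}$, so that $u_n\to e$ and $\Phi(u_ng_n)=\gamma_n\Phi(ug)$. Translations are continuous for convergence in measure. Hence the Hausdorff distance between $\Phi(u_ng_n)$ and $\Phi(g_n)$ tends to $0$ in measure.

On the other hand, the class of each point of $\Phi(g_n)$ contains a ball around it, of a radius $\varrho(g_n)>0$ whose law does not depend on $n$. So, with probability tending to $1$, each point of $\Phi(g_n)$ is $g_n$-equivalent to a point of $\Phi(u_ng_n)$. Applying $\gamma_n^{-1}$ proves the lemma.
\end{proof}

For $z\in\Phi(g)$, let $z_g(u)$ denote the point of $\Phi(ug)\cap W(g,z)$, whenever there is exactly one. For each $u\in U^-$, the map
\[
x=[g,z]\longmapsto u*x=[ug,z_g(u)]
\]
is defined almost everywhere and preserves $\mu$. By Lemma \ref{lem:invariance} and \eqref{eq:Phi}, for $v\in U^-$, $z'=z_g(v)$ and $b\in A$,
\begin{equation}\label{eq:rules}
\begin{aligned}
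z'_{vg}(u)&=z_g(uv), &\qquad \cP^s(vg,z')&=\cP^s(g,z),\\
z_{bg}(u)&=z_g(b^{-1}ub), & \cP^s(bg,z)&=\cP^s(g,z).
\end{aligned}
\end{equation}

\subsection{Smoothness of the boundary map}

\begin{lemma}\label{lem:polyn}
For almost every $x=[g,z]$ and every $f\in\cP^s(g,z)$, the function $u\mapsto f(z_g(u))$ agrees almost everywhere on $U^-$ with a polynomial.
\end{lemma}

\begin{proof}
Let $U<U^-$ be a connected closed subgroup. By Fubini's theorem, for almost every $x$ the point $z_g(u)$ is defined for almost every $u\in U$. The functions $u\mapsto f(z_g(u))$, with $f\in\cP^s(g,z)$, form a finite-dimensional subspace $V_U(x)$ of the space $L^0(U)$ of measurable functions modulo null sets.

\emph{Step 1: $U=\exp(\R E)$ with $E\in\fg_\beta$.} As $r\geq2$, some $b\in A\setminus\{e\}$ centralizes $U$. By \eqref{eq:rules}, $V_U(bx)=V_U(x)$. A closed subspace of the separable metric space $L^0(U)$ is determined by its distances to a countable dense set. Since $b$ is ergodic, $V_U(x)$ is almost everywhere equal to a fixed space $V\subset L^0(\R)$.

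By \eqref{eq:rules} again, $V$ is invariant under translations and positive dilations. Translations act continuously on $V$. So the elements of $V$ agree almost everywhere with matrix coefficients of a one-parameter linear group, that is, with exponential polynomials. The finite set of their frequencies is invariant under dilations, so it is $\{0\}$. Hence $V$ consists of polynomials.

\emph{Step 2: induction.} Take a basis $E_1,E_2,\dots$ of $\fu^-$ made of root vectors, ordered so that $\beta(X_0)$ is non-decreasing. Then $E_1,\dots,E_j$ span an ideal of $\fu^-$; let $U_j$ be the corresponding subgroup. We show that $V_{U_j}(x)$ almost surely consists of polynomials of bounded degree. Step 1 gives the case $j=1$.

Put $u_t=\exp(tE_{j+1})$ and $F(t,v)=f(z_g(u_tv))$ for $v\in U_j$. For almost every $v$, Step 1 at the point $v*x$ shows that $F(\cdot,v)$ is a polynomial of bounded degree. Next write $u_tv=(u_tvu_t^{-1})u_t$. Conjugation by $u_t$ is linear in exponential coordinates on $U_j$. So, for almost every $t$, the induction hypothesis at the point $u_t*x$ shows that $F(t,\cdot)$ is a polynomial of bounded degree. Lagrange interpolation at finitely many generic values of $t$ shows that $F$ is almost everywhere a polynomial of bounded degree. This completes the induction.
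\end{proof}

\begin{proposition}\label{prop:smooth}
The map $\Phi$ agrees almost everywhere with a smooth map from $Q_0\backslash G$ to the manifold of $N$-element subsets of $M$.
\end{proposition}

\begin{proof}
Fix a typical $g$ and $z\in\Phi(g)$, with its chart $y:W(g,z)\to\R^d$. By Lemma \ref{lem:polyn}, $y(z_g(u))$ agrees almost everywhere with a polynomial map $p(u)$. Thus $z_g$ agrees almost everywhere with $y^{-1}\circ p$, which is smooth on the open conull set $p^{-1}(y(W(g,z)))$. The $N$ branches obtained in this way take values in disjoint open sets.

The map $u\mapsto Q_0ug$ is an open embedding. So $\Phi$ agrees almost everywhere with a smooth map on some non-empty open subset of $Q_0\backslash G$. The union of all such open sets is $\Gamma$-invariant. As $Q_0\backslash G$ is a connected finite cover of a flag manifold, Lemma \ref{lem:cover} shows that this union is everything.
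\end{proof}

\subsection{The embedding}

We now take $\Phi$ smooth, so that \eqref{eq:Phi} holds everywhere. The support of $\mu$ is $\{[g,z]:z\in\Phi(g)\}$, a finite cover of $G/\Gamma$. For $x=[g,z]$ in this support, let
\[
\delta_x:\fg\to T_zM
\]
be the derivative at $0$ of the branch through $z$ of $E\mapsto\Phi(\exp(E)g)$. By \eqref{eq:Phi},
\begin{equation}\label{eq:delta}
\delta_{cx}\circ\Ad(c)=dc\circ\delta_x\qquad(c\in Z),
\end{equation}
where $dc$ is the vertical derivative.

The law of $\ker\delta_x$ is thus an $A$-invariant probability measure on a Grassmannian of $\fg$. Elements of $\Ad(A)$ are diagonalizable with positive eigenvalues, so their recurrent points on a Grassmannian are fixed. By ergodicity, $\ker\delta_x$ is almost everywhere equal to a fixed subspace $\fq$. By continuity, $\fq\subset\ker\delta_x$ for every $x$.

It follows that $\fq$ is the Lie algebra of the closed group $\{h:\Phi(hg)=\Phi(g)\text{ for all }g\}$. It contains $\fq_0$, so it is parabolic. It is proper because $\mu$ is not $G$-invariant. Let $Q$ be its normalizer and $Q^\circ$ the identity component, which has finite index in $Q$.

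\begin{proposition}\label{prop:embed}
The set $\bigcup_{g\in G}\Phi(g)$ is a compact $\Gamma$-invariant submanifold of $M$, and it is an equivariant finite cover of $Q\backslash G$.
\end{proposition}

\begin{proof}
The graph of $\Phi$ in $(Q^\circ\backslash G)\times M$ is an equivariant finite cover of $Q\backslash G$. The set where its projection to $M$ fails to be an immersion is closed, invariant and null. It is empty by Lemma \ref{lem:cover}.

Let $\Sigma$ be the image of this graph in $(Q\backslash G)\times M$. Locally it is a finite union of graphs of immersions. The number of points in a fiber of $\Sigma\to Q\backslash G$ is lower semicontinuous and invariant, hence constant. So two local branches that agree at a point agree nearby. Thus $\Sigma$ is a finite cover of $Q\backslash G$, and $\Sigma\to M$ is an immersion.

The pairs of distinct points of $\Sigma$ with the same image in $M$ form an invariant set. It is compact, because an immersion is locally injective. Its projection to $(Q\backslash G)^2$ misses the diagonal, so it is empty by proximality. Hence $\Sigma\to M$ is an embedding.
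\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $F$ be a minimal set. Choose an admissible measure on $(G\times F)/\Gamma$; it is contracting by Proposition \ref{prop:all}. The submanifold of Proposition \ref{prop:embed} is contained in $F$, so it equals $F$.

For a typical point $[g,z]$, the set $O_F=\Gamma\cdot W(g,z)$ is an open neighborhood of $F$. The orbit closure of each of its points meets $F$, so $O_F$ meets no other minimal set. Every orbit closure contains a minimal set, so the sets $O_F$ cover $M$. By compactness there are finitely many minimal sets.
\end{proof}

\section{The centralizer of the Cartan subspace}\label{s:centralizer}

\subsection{Proof of Theorem \ref{thm:main}(3)}

Take a contracting measure $\mu$, which exists by Theorem \ref{k:BFH} and Proposition \ref{prop:bound}. Keep the notation of Section \ref{s:minimal}. Put $V=\fg/\fq$, so that $\delta_x$ induces an injection of $V$ into $T_zM$.

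Let $\bar Z<\GL(V)$ be the image of $Z$. It is the identity component of a real algebraic group, and all its elements are semisimple. Its Lie algebra is $\fm\oplus\fa$. Indeed, an element of $\fm\oplus\fa$ acting trivially on $V$ centralizes the nilradical opposite to $\fq$. By duality it also centralizes the nilradical of $\fq$, and these two subalgebras generate $\fg$.

Choose a measurable section of $\cH$, identifying $D_z$ with $\R^k$. Then $Z$ acts on $D$ through a cocycle $h(c,x)\in H$. For $1\leq j\leq s$, define
\[
L^j_x=\big\{(\xi,v)\in(\R^k)^{\otimes j}\oplus V\ :\ \delta_xv\in D^j_z\ \text{ and }\ \delta_xv\equiv b^j_z(\xi)\bmod D^{j-1}_z\big\}.
\]
The tuple $L_x=(L^1_x,\dots,L^s_x)$ lies in a product of Grassmannians, on which $H\times\bar Z$ acts with locally closed orbits. By \eqref{eq:bracket} and \eqref{eq:delta},
\[
L_{cx}=(h(c,x),\Ad c)\,L_x\qquad(c\in Z).
\]
By ergodicity, almost all $L_x$ lie in the orbit of a single point $L_{x_0}$. Let $S<H\times\bar Z$ be its stabilizer, which is algebraic up to finite index.

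\emph{The projection $S\to\bar Z$ is onto.} Let $\bar S$ be its image. The map $x\mapsto L_x$ induces a $Z$-equivariant map to $\bar Z/\bar S$. The image of $\mu$ is $Z$-invariant and $A$-ergodic. Orbits of $A$ in $\bar Z/\bar S$ are locally closed, so this measure is carried by one orbit $A/A_1$. The stabilizer $A_1$ has finitely many components, and it has finite covolume in $A\simeq\R^r$. So $A_1=A$, and the measure is a Dirac mass. As it is $Z$-invariant, $\bar S=\bar Z$.

\emph{The projection $S\to H$ is injective.} Let $(1,c)\in S$, and write $\delta=\delta_{x_0}$. Suppose that $\delta v\in D^j$. Since $b^j$ is onto, there is $\xi$ with $(\xi,v)\in L^j_{x_0}$. Then also $(\xi,cv)\in L^j_{x_0}$, and so $\delta(cv-v)\in D^{j-1}$. As $\delta$ is injective, $(c-1)^s=0$. But $c$ is semisimple, so $c=1$.

The unipotent radical of $S$ maps trivially to $\bar Z$. Hence a reductive Levi factor of $S$ maps onto $\bar Z$. It contains a connected normal subgroup, again algebraic up to finite index, which is mapped onto $\bar Z$ with finite kernel. Projecting this subgroup to $H$ embeds $\fm\oplus\fa$ into $\fh$. Algebraic homomorphisms with finite kernel preserve the split part of a torus, so $\fa$ is sent onto the Lie algebra of a split torus. This torus is maximal because $r=\Rk H$. The proof of Theorem \ref{thm:main} is complete. \qed

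\subsection{Proof of Theorem \ref{thm:rank}}

Apply Theorem \ref{thm:main} with $H=\GL_k(\R)$, whose rank is $k$. This gives $k(\Gamma)\geq r$.

Suppose that $k=r$. The Lie algebra of a maximal split torus of $\GL_k(\R)$ is its own centralizer. So (3) gives $\fm=0$, which means that $G$ is split. The statement on Carnot groups was proved in Section \ref{s:flat}.

Conversely, if $G$ is split, Example \ref{ex:flag} gives an invariant bracket-generating distribution of rank $r$ on $G/P$. The action of $\Gamma$ on $G/P$ is proximal, hence not isometric. So $k(\Gamma)=r$. \qed

\end{document}
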